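\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1.3in,bottom=1.3in,left=1.1in,right=0.9in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\swapnumbers
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Notation}[equation]{Notation}
\newtheorem{Defn}[equation]{Definition}
\newtheorem{Remark}[equation]{Remark}
\def\leq{\leqslant}\def\geq{\geqslant}
\def\F{\mathbb F}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\X{\mathbb X}
\def\cO{\mathcal O}\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cW{\mathcal W}\def\cS{\mathcal S}
\def\fA{\mathfrak A}\def\fB{\mathfrak B}\def\fC{\mathfrak C}\def\fD{\mathfrak D}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\fc{\mathfrak c}\def\fh{\mathfrak h}
\def\fl{\mathfrak l}\def\fn{\mathfrak n}\def\fp{\mathfrak p}\def\fr{\mathfrak r}
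\def\fs{\mathfrak s}\def\ft{\mathfrak t}\def\fu{\mathfrak u}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title{The range of Kirillov's orbit method for $p$-Sylow subgroups\\ of finite classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kirillov's orbit method expresses the irreducible characters of a finite unipotent group through its coadjoint orbits, provided the characteristic $p$ is large. Let $U$ be a $p$-Sylow subgroup of $GL_N(q)$ or, for odd $p$, of a split orthogonal or symplectic group of degree $N$. We show that Kirillov's character formula holds for $U$ whenever $N\leq 6p$. This bound is exact for $GL_N(q)$, and exact up to an additive constant for the other groups. It comes from a theorem on polarizations which is valid in every characteristic. The same theorem determines, for all $N$ and $q$, the field generated by the character values of the unitriangular group: it is $\Q(\zeta_{p^e})$, where $e$ is the least positive integer with $N\leq 6p^e$. The number six enters through the weighted projective line of type $(2,3,6)$.
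\end{abstract}

\section{Introduction}

Let $q$ be a power of the prime $p$. Listing the irreducible complex characters of the group $U_N(q)$ of upper unitriangular matrices for all $N$ and $q$ is a wild problem. One response is to ask for less and to bundle the characters into supercharacters, as in the work of Andr\'e \cite{andre}, Yan \cite{yan}, and Diaconis and Isaacs \cite{DI}. For the $p$-Sylow subgroups $U$ of orthogonal and symplectic groups this was done by Andr\'e and Neto \cite{AN}. Guo, Jedlitschky and Dipper \cite{GJD} split the Andr\'e--Neto supercharacters further by a monomial variant of the orbit method, and asked for a finer supercharacter theory.

The other response is to keep the irreducible characters and to turn the problem into linear algebra. This is the orbit method itself. It attaches to each coadjoint orbit $\cO$ the class function
\begin{equation}\label{formula}
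\psi_\cO(E(x))=|\cO|^{-1/2}\sum_{\mu\in\cO}\theta(\mu(x)),
\end{equation}
where $x$ runs through the Lie algebra, $\theta$ is a non-trivial additive character of $\F_q$, and $E$ stands in for the exponential map. When these functions are the irreducible characters, no finer description is possible, and every classification of coadjoint orbits, such as the recent one in \cite{IV}, is a classification of characters. The basic question is when this happens.

By Kazhdan \cite{kazhdan} it happens for $p\geq N$. Kirillov \cite{kirillov} conjectured that for $U_N(q)$ it always does, with $E(x)=1+x$. Isaacs and Karagueuzian \cite{IK} refuted this by finding an element of $U_{13}(2)$ which is not conjugate to its inverse. Evseev \cite{evseev} verified the conjecture for $N\leq12$ by computer, and Sangroniz \cite{sangroniz} proved the version with a truncated exponential for $N<2p$. Marberg \cite{exotic} constructed, for $N>6p^e$, irreducible characters of $U_N(q)$ with values outside $\Q(\zeta_{p^e})$. So no formula like \eqref{formula} can hold for $N>6p$. These results do not decide the range $2p\leq N\leq 6p$ for $p\geq3$, and they do not determine the field of character values.

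In this paper we show that Marberg's examples mark the true boundary. \emph{The functions \eqref{formula} are the irreducible characters of $U_N(q)$ if and only if $N\leq6p$. For all $N\geq 2$ and $q$ the character values of $U_N(q)$ generate $\Q(\zeta_{p^e})$, where $e\geq1$ is minimal with $N\leq6p^e$.} For the groups $U$ of type $\fB_n$, $\fC_n$ and $\fD_n$ in odd characteristic we prove the character formula for $N\leq6p$ as well, and we show that it fails for $N\geq6p+15$. All positive statements follow from one theorem, which has no hypothesis on the characteristic: if $m\geq2$ and $N\leq6m$, then every linear form $\lambda$ has a polarization $\fh$ which is an associative algebra and satisfies $\lambda(\fh^m)=0$. In the words of the orbit method, $U$ behaves like a group of nilpotency class less than $m$, although its class may be almost $6m$.

The proof cuts the natural module into six blocks and uses that linear forms on the nilradical of a flag of length six can be graded. The special role of length six is known from the work of Dlab and Ringel \cite{DR} and of Hille and R\"ohrle \cite{HR}, and close relatives of this gradability are known for the preprojective algebra of type $\fA_5$ \cite{GLS} and for simple elliptic singularities \cite{kahn}. We give a direct proof over fields of any characteristic. It rests on the theory of Geigle and Lenzing \cite{GL} and on Langton's elementary modifications \cite{langton}, used as in \cite{CS}. The passage from there to polarizations refines Marberg's iteration of kernels \cite{iterative}, so as to respect an involution.

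Section \ref{setup} fixes notation and recalls how polarizations produce the functions \eqref{formula}. In section \ref{secsix} we grade flags of length six. In section \ref{secchain} we deduce a vanishing theorem for products, and in section \ref{secpol} we construct the polarizations. The last section contains the main theorem and its consequences.

\section{Set up}\label{setup}

The material of this section is standard. We include the short proofs, since the characteristic may be small.

\begin{Notation}\quad
\begin{enumerate}
\item[1)] Let $N\geq2$. We write $J$ for the algebra of strictly upper triangular $N\times N$-matrices over $\F_q$ and $\fb$ for the algebra of all upper triangular ones. Subalgebras are associative subalgebras. For a subalgebra $\fs$ of $J$, the ideal $\fs^m$ is the span of all products of $m$ elements of $\fs$.
\item[2)] In type $\fA$ we put $U=1+J=U_N(q)$ and $\fu=J$.
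\item[3)] In types $\fB$, $\fC$ and $\fD$ the prime $p$ is odd, and $\F_q^N$ carries a non-degenerate symmetric or alternating form whose Gram matrix is supported on the anti-diagonal ($N\geq4$ in type $\fD$). The adjoint $x\mapsto x^*$ preserves $J$. We put
\[
U=\{g\in1+J\mid g^*g=1\},\qquad \fu=\{x\in J\mid x^*=-x\}.
\]
Thus $U$ is a $p$-Sylow subgroup of $SO_N(q)$, $Sp_N(q)$ or $SO_N^+(q)$. A subspace of $J$ is {\bf symmetric} if it is stable under $*$. In type $\fA$ every subspace counts as symmetric.
\item[4)] Let $\fu^\vee$ be the dual space of $\fu$. In types $\fB,\fC,\fD$ we identify it with the space of linear forms $\lambda$ on $J$ satisfying $\lambda(x^*)=-\lambda(x)$. The {\bf coadjoint orbits} are the $U$-orbits on $\fu^\vee$.
\item[5)] Let $E(X)\in\F_p[[X]]$ be the reduction of the Artin--Hasse series $\exp(\sum_{i\geq0}X^{p^i}/p^i)$. It is congruent to $\sum_{i<p}X^i/i!$ modulo $X^p$, and $E(X)E(-X)=1$ if $p$ is odd. Hence $E$ is a $U$-equivariant bijection $\fu\to U$. It maps $\fs\cap\fu$ onto the subgroup $(1+\fs)\cap U$ for every subalgebra $\fs$.
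\item[6)] We fix a non-trivial character $\theta$ of $(\F_q,+)$. The functions $\psi_\cO$ defined by \eqref{formula} are the {\bf Kirillov functions} of $U$. By Fourier inversion on $\fu$ they form an orthonormal basis of the space of class functions.\hfill$\square$
\end{enumerate}
\end{Notation}

\begin{Defn}
Let $\lambda\in\fu^\vee$. Orthogonal complements in $J$ refer to the alternating form $\lambda([x,y])$. A subalgebra $\fs$ of $J$ is {\bf coisotropic} if $\fs^\perp\subseteq\fs$, and it is a {\bf polarization} of $\lambda$ if $\fs^\perp=\fs$.\hfill$\square$
\end{Defn}

\begin{Lemma}\label{induce}
Let $\fh$ be a symmetric polarization of $\lambda\in\cO$ and put $\fh_0=\fh\cap\fu$. Then for $x\in\fu$
\[
\psi_\cO(E(x))=\frac1{|\fh_0|}\sum_{g\in U,\ gxg^{-1}\in\fh}\theta(\lambda(gxg^{-1})).
\]
\end{Lemma}
\begin{proof}
An element $g\in1+J$ fixes $\lambda$ if and only if $\lambda(gy)=\lambda(yg)$ for all $y\in J$, that is, if and only if $g-1\in J^\perp$. So the stabilizer of $\lambda$ in $U$ has the same order as $\fc=J^\perp\cap\fu$. In types $\fB,\fC,\fD$ the two eigenspaces of $*$ are orthogonal. In all types, therefore, $\fh_0$ is a maximal isotropic subspace of $\fu$ and $\fc$ is the radical, whence
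\[
|\fu|/|\fh_0|=|\fh_0|/|\fc|=|\cO|^{1/2}.
\]
The group $H=E(\fh_0)$ fixes the restriction of $\lambda$ to $\fh_0$ and contains the stabilizer of $\lambda$. Comparing sizes, the orbit $H\lambda$ consists of all $\mu\in\fu^\vee$ which agree with $\lambda$ on $\fh_0$. The average of $\theta(\mu(y))$ over this orbit is $\theta(\lambda(y))$ for $y\in\fh_0$ and zero otherwise. So the right hand side of the claim equals $|\fh_0|^{-1}\sum_{g\in U}\theta(\lambda(gxg^{-1}))$, which is $|\fc||\fh_0|^{-1}\sum_{\mu\in\cO}\theta(\mu(x))$.
\end{proof}

\begin{Lemma}\label{vergne}
Every symmetric coisotropic subalgebra $\fs$ contains a symmetric polarization of $\lambda$.
\end{Lemma}
\begin{proof}
We use Vergne's construction. Refine the chain of powers of $\fs$ to a complete flag $I_1\subset I_2\subset\dots$ of symmetric ideals of $\fs$, and put $\fr_i=I_i\cap I_i^\perp$. By \cite[1.12.3]{dixmier} the symmetric space $\fh=\sum\fr_i$ is maximal isotropic in $\fs$. Since $\fs$ is coisotropic, $\fh$ is maximal isotropic in $J$. The identity $[xy,z]=[x,yz]+[y,zx]$ shows that $\fr_i\fr_j$ and $\fr_j\fr_i$ lie in $\fr_i$ for $i\leq j$. So $\fh$ is a subalgebra.
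\end{proof}

\section{Flags of length six}\label{secsix}

Throughout this section $k$ is an algebraically closed field, $V$ is a finite dimensional $k$-space with a flag
\[
0=W_0\subseteq W_1\subseteq\dots\subseteq W_6=V,
\]
and $\fp\subseteq\End V$ is the algebra of endomorphisms preserving this flag. We shall show that every $\Lambda\in\End V$ is homogeneous modulo $\fp$ for a suitable grading of $V$. For this we view $\Lambda$ as the velocity of a flag which moves along the cusp $v^2=u^3$.

\begin{Notation}\label{rings}
Let $S=k[u,v]$, $\Delta=v^2-u^3$ and $T=S[z]/(z^6-\Delta)$. We grade $T$ by $\Z\oplus\Z/6\Z$, giving $u,v,z$ the bidegrees $(2,0),(3,0),(1,1)$. The first entry of a bidegree is called {\bf degree} and the second one {\bf class}. Put
\[
T_1=T[u^{-1}],\quad T_2=T[(vz)^{-1}],\quad T_{12}=T[(uvz)^{-1}],\quad S_1=S[u^{-1}],\quad S_2=S[(v\Delta)^{-1}].
\]
Thus $T_i=\bigoplus_{j=0}^5z^jS_i$. For each of these rings $\Gamma$, let $\widehat\Gamma$ be the ring of formal sums $\sum_{d\geq d_0}f_d$ with $f_d\in\Gamma$ of degree $d$. These rings are still graded by class, and $\widehat S_1\cap\widehat S_2=\widehat S=k[[u,v]]$.\hfill$\square$
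\end{Notation}

The bigraded ring $T$ is the coordinate ring of the weighted projective line $\X$ of type $(2,3,6)$. We need the following facts from \cite{GL}.
\begin{enumerate}
\item[a)] The affine open sets $u\neq0$ and $vz\neq0$ cover $\X$, and all homogeneous ideals of $T_1$ and $T_2$ are principal. A vector bundle on $\X$ is a pair of free bigraded modules of finite rank over $T_1$ and $T_2$, together with an isomorphism between them over $T_{12}$. The \v Cech complex of this cover computes $\Ext^1$ between vector bundles.
\item[b)] Every vector bundle $\cE\neq0$ has a Harder--Narasimhan filtration by subbundles, whose factors are semistable of strictly decreasing slopes (the slope is degree divided by rank). Let $\mu^+(\cE)$ and $\mu^-(\cE)$ be the largest and the smallest of these slopes. Then $\Hom(\cE,\cF)=0$ if $\mu^-(\cE)>\mu^+(\cF)$. Twisting by a bidegree $(d,c)$ adds $d$ to all slopes. We write $\cE(d)$ for the twist by $(d,0)$.
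\item[c)] Serre duality holds: $\Ext^1(\cE,\cF)$ is dual to $\Hom(\cF,\cE(\omega))$, where $\omega$ has degree $6-3-2-1=0$.
\end{enumerate}
The vanishing of the degree in c) is the only reason for the number six in this paper.

\begin{Defn}
Let $M$ be a free $\widehat T_{12}$-module of finite rank which is graded by class. For $i=1,2$ let $M_i$ be a $\widehat T_i$-submodule. A {\bf frame} consists of a basis $(f_j)$ of $M_1$ and a basis $(e_i)$ of $M_2$, together with integers $\deg f_j$ and $\deg e_i$, subject to the following conditions. Both families are bases of $M$ and each of their members has a class. If $f_j=\sum_ie_ig_{ij}$, then
\[
g=g_0+g_1+g_2+\cdots,
\]
where the $(i,j)$-entry of $g_r$ has degree $\deg f_j-\deg e_i+r$, and $g_0$ is invertible over $T_{12}$. The frame is {\bf split} if $g=g_0$.\hfill$\square$
\end{Defn}

By a) the matrix $g_0$ of a frame defines a vector bundle $\cE$ on $\X$, and $g_r$ represents an element of $\Ext^1(\cE,\cE(r))$.

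\begin{Prop}\label{split}
If $(M,M_1,M_2)$ has a frame, then it has a split frame.
\end{Prop}
\begin{proof}
We first find a frame with $\mu^+(\cE)-\mu^-(\cE)<1$. Suppose that this difference is at least $1$. Let $\cE'$ be the first step of the Harder--Narasimhan filtration and $\cE''=\cE/\cE'$. After homogeneous base changes over $T_1$ and $T_2$, an initial segment of each basis spans $\cE'$. Then $g_0$ is block upper triangular.

Now raise by one the degrees assigned to the members of these two initial segments. This does not affect the diagonal blocks of $g_0$. The upper right block of $g_0$ becomes part of the new $g_1$, and the lower left block of $g_1$ becomes part of the new $g_0$. We obtain a new frame, whose bundle $\cE_{\rm new}$ is an extension
\[
0\longrightarrow\cE''\longrightarrow\cE_{\rm new}\longrightarrow\cE'(-1)\longrightarrow0.
\]
Hence
\begin{align*}
\mu^+(\cE_{\rm new})&\leq\max\{\mu^+(\cE''),\,\mu^+(\cE)-1\}<\mu^+(\cE),\\
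\mu^-(\cE_{\rm new})&\geq\min\{\mu^-(\cE),\,\mu^+(\cE)-1\}=\mu^-(\cE).
\end{align*}
So $\mu^+-\mu^-$ has decreased. The denominators of all slopes are bounded by the rank, and after finitely many steps we reach $\mu^+(\cE)-\mu^-(\cE)<1$.

For $r\geq1$ we then have $\mu^-(\cE(r))>\mu^+(\cE(\omega))$. By b) and c) this gives $\Ext^1(\cE,\cE(r))=0$. Suppose that $g_1=\dots=g_{r-1}=0$. We can write $g_r=h_2g_0-g_0h_1$, where $h_i$ is a matrix over $T_i$ which raises bidegrees by $(r,0)$. Changing the bases replaces $g$ by $(1+h_2)^{-1}g(1+h_1)$. This keeps $g_0,\dots,g_{r-1}$ and makes $g_r$ zero. The products of these base changes over all $r$ converge over $\widehat T_1$ and $\widehat T_2$, and they yield a split frame.
\end{proof}

\begin{Theorem}\label{grading}
Let $\Lambda\in\End V$. There is a grading $V=\bigoplus_{d\in\Z}V^d$ such that all $W_j$ are graded subspaces and $\Lambda$ is congruent modulo $\fp$ to its component $\Lambda_{-1}$ of degree $-1$.
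\end{Theorem}
\begin{proof}
Choose a basis $e_1,\dots,e_n$ of $V$ adapted to the flag, and define $0\leq a_i\leq5$ by $e_i\in W_{a_i+1}\setminus W_{a_i}$. Let $\pi=v/u\in S_1$, an element of degree one. Put $M=V\otimes\widehat T_{12}$, with $V$ of class zero, and $M_2=V\otimes\widehat T_2$. Let $M_1$ be the $\widehat T_1$-span of the elements
\[
f_i=z^{a_i}(1+\pi\Lambda)e_i .
\]
With $\deg e_i=0$ and $\deg f_i=a_i$ this is a frame.

Let $\nu:\widehat S_1\to k((t))$ be given by $u\mapsto t^2$ and $v\mapsto t^3$. Its kernel is $\Delta\widehat S_1$, and we have $\nu(\pi)=t$ and $\nu(\widehat S)=k+t^2k[[t]]$. For $1\leq j\leq6$ put
\[
\cW_j=(1+t\Lambda)W_j[[t]],\qquad F_j=\{x\in V\otimes\widehat S\mid\nu(x)\in\cW_j\}.
\]
The part of $M_1$ of class $j-1$ is $z^{j-1}$ times the $\widehat S_1$-span of the elements $(1+\pi\Lambda)e_i$ with $a_i<j$ and $\Delta(1+\pi\Lambda)e_i$ with $a_i\geq j$. Hence the part of $M_1\cap M_2$ of class $j-1$ is $z^{j-1}F_j$.

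By \ref{split} there is a split frame. Its two bases define the same notion of degree on $M$. So each $x\in M$ is a convergent sum of homogeneous components, and taking components preserves $M_1$, $M_2$ and the class. Consequently each $F_j$ contains the components of its elements. This applies in particular to $F_6=V\otimes\widehat S$. Hence there are homogeneous elements $b_1,\dots,b_n\in V\otimes\widehat S$ whose constant terms $\bar b_i$ form a basis of $V$. We grade $V$ by giving $\bar b_i$ the degree of $b_i$. Let $\gamma$ be the $\widehat S$-linear automorphism of $V\otimes\widehat S$ with $\gamma(\bar b_i)=b_i$. Then $\gamma^{-1}F_j$ contains the components of its elements for the tensor product grading of $V\otimes\widehat S$.

Since $\nu(\gamma)\equiv1$ modulo $t^2$, the direct summand $\cW_j'=\nu(\gamma)^{-1}\cW_j$ of $V[[t]]$ has the form
\[
\cW'_j=(1+t\Lambda+O(t^2))\,W_j[[t]].
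\]
We have $t^2\cW_j'\subseteq\nu(\gamma^{-1}F_j)\subseteq\cW'_j$. Therefore $\cW'_j$ contains the components of its elements too, where $\deg t=1$. Reducing modulo $t$ shows that $W_j$ is graded. Let $w\in W_j$ have degree $d$. Then $\cW_j'$ contains an element $w+t\Lambda w+O(t^2)$, and also its component $w+t\Lambda_{-1}w+O(t^2)$ of degree $d$. Subtracting, dividing by $t$ and reducing modulo $t$ gives $(\Lambda-\Lambda_{-1})w\in W_j$.
\end{proof}

Let $A=\{x\in\fp\mid[\Lambda,x]\in\fp\}$. This is a subalgebra of $\fp$ containing $1$. For a grading as in \ref{grading} it is graded, say $A=\bigoplus A^d$, because we may replace $\Lambda$ by $\Lambda_{-1}$ in its definition.

\begin{Lemma}\label{radical}
The grading in \ref{grading} can be chosen such that $A^d\subseteq\rad A$ for all $d\neq0$.
\end{Lemma}
\begin{proof}
Write $1=\sum\iota_i$ with primitive orthogonal idempotents $\iota_i\in A$. Then $W_j=\bigoplus\iota_iW_j$ and $\Lambda\equiv\sum\iota_i\Lambda\iota_i$ modulo $\fp$. So we may grade the summands $\iota_iV$ separately. We apply \ref{grading} to one idempotent from each $A^\times$-conjugacy class, and transport the grading to the conjugate summands by units of $A$.

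Let $x\in\iota_jA^d\iota_i$ with $d\neq0$. If $\iota_i$ and $\iota_j$ are not conjugate, then $x\in\rad A$. Otherwise there is $g\in\iota_jA^0\iota_i$ with an inverse $g'\in\iota_iA^0\iota_j$. The element $g'x$ of the local ring $\iota_iA\iota_i$ has non-zero degree, so it is nilpotent and lies in the radical. Hence $x=gg'x\in\rad A$.
\end{proof}

\section{Chains}\label{secchain}

We return to the notation of section \ref{setup} and fix a linear form $\lambda$ on $J$. In this section and the next, $m$ is an integer with
\begin{equation}\label{m}
m\geq2\quad\text{and}\quad N\leq6m.
\end{equation}

\begin{Defn}
Let $\fs$ be a subalgebra of $J$. A {\bf chain} in $\fs$ is a family $(x^{(j)})_{j\in\Z}$ of elements of $\fs$ such that
\[
\lambda(x^{(j)}y)=\lambda(yx^{(j+1)})\quad\text{for all }y\in\fs,\ j\in\Z.
\]
The members of chains in $\fs$ are the {\bf chain elements} of $\fs$.\hfill$\square$
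\end{Defn}

Shifts and termwise products of chains are again chains. For example, each element of $J^\perp$ forms a constant chain in $J$.

\begin{Theorem}\label{vanish}
If $x_1,\dots,x_m$ are chain elements of $J$, then $\lambda(x_1\cdots x_m)=0$.
\end{Theorem}
\begin{proof}
We extend scalars to the algebraic closure $k$ of $\F_q$ and write $\lambda(y)=\tr(\Lambda y)$. Choose chains with $x_i^{(0)}=x_i$. The annihilator of $J$ under the trace form is $\fb$, so the chain condition says that
\[
\beta_i^{(j)}:=\Lambda x_i^{(j)}-x_i^{(j+1)}\Lambda\in\fb.
\]
Let $W_i$ be spanned by the first $\min(im,N)$ standard basis vectors of $V=k^N$. By \eqref{m} we have $W_6=V$. We call the spaces $W_i/W_{i-1}$ blocks. They have dimension at most $m$. Let $\fn$ be the ideal of $\fp$ which acts as zero on all blocks. Then $\fb\subseteq\fp$ and $J^m\subseteq\fn$, and the trace vanishes on $\fn$. Choose a grading as in \ref{grading} and \ref{radical}, and let $\epsilon_d\in\fp$ be the projection onto $V^d$. Thus $\Lambda_{-1}\epsilon_d=\epsilon_{d-1}\Lambda_{-1}$.

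\smallskip
\emph{Step 1. If $s$ is a chain element of $J$, then $\epsilon_ds$ is nilpotent for every $d$.}
Since $\epsilon_aA^c=A^c\epsilon_{a-c}$, the space $\cS=\sum_aA\epsilon_a$ is an algebra. By \ref{radical} the radical of $A$ is graded, so $I=\sum_a(\rad A)\epsilon_a$ is a nilpotent ideal of $\cS$. Again by \ref{radical}, each $\epsilon_d$ is central in $\cS/I$.

Let $(s^{(j)})$ be a chain with $s^{(0)}=s$. For integers $a,c$ consider the finite sum
\[
y=\sum_j\epsilon_{a+c-j}\,s^{(j)}\,\epsilon_{a-j}\in\fp .
\]
From $\Lambda_{-1}s^{(j)}\equiv s^{(j+1)}\Lambda_{-1}$ we get $\Lambda_{-1}y\equiv y\Lambda_{-1}$ modulo $\fp$. So $y\in A$, and $\epsilon_{a+c}s\epsilon_a=y\epsilon_a\in\cS$. Summing over $a$ and $c$ gives $s\in\cS$. As $s$ is nilpotent, $\epsilon_ds$ is nilpotent modulo $I$, and hence nilpotent.

\smallskip
\emph{Step 2. Put $X^{(j)}=x_1^{(j)}\cdots x_m^{(j)}\in\fn$ and $\Theta^{(j)}=\Lambda X^{(j)}-X^{(j+1)}\Lambda$. Then $\tr(\epsilon_d\Theta^{(j)})=0$ for all $d$ and $j$.}
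We have
\[
\Theta^{(j)}=\sum_{i=1}^m x_1^{(j+1)}\cdots x_{i-1}^{(j+1)}\;\beta_i^{(j)}\;x_{i+1}^{(j)}\cdots x_m^{(j)}\ \in\ \fp.
\]
Fix one summand, and let $s$ be the product obtained from it by omitting $\beta_i^{(j)}$. Since $m\geq2$, this is a chain element of $J$. On a block of dimension less than $m$ the summand acts as zero. On a block of dimension $m$ it acts as $s$ multiplied by the $i$-th diagonal entry of $\beta_i^{(j)}$ in that block. By step 1 the trace of $\epsilon_ds$ on each block is zero, and the claim follows.

\smallskip
\emph{Step 3.} Since $\Lambda-\Lambda_{-1}\in\fp$, we have $\Lambda_{-1}X^{(j)}-X^{(j+1)}\Lambda_{-1}\equiv\Theta^{(j)}$ modulo $\fn$. Put $a_d^{(j)}=\tr(\epsilon_d\Lambda_{-1}X^{(j)})$. Step 2 gives
\[
a_d^{(j)}=\tr(\epsilon_dX^{(j+1)}\Lambda_{-1})=\tr(\epsilon_{d-1}\Lambda_{-1}X^{(j+1)})=a_{d-1}^{(j+1)}.
\]
Hence $a_d^{(0)}=a_{d-r}^{(r)}$ for all $r\geq0$. This is zero for large $r$, because then $\epsilon_{d-r}=0$. Therefore
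\[
\lambda(x_1\cdots x_m)=\tr(\Lambda_{-1}X^{(0)})=\sum_da_d^{(0)}=0.\qedhere
\]
\end{proof}

\section{Short polarizations}\label{secpol}

Let $\lambda\in\fu^\vee$. We now shrink $J$ until all its elements are chain elements, taking care not to lose the conclusion of \ref{vanish}.

\begin{Defn}
A subalgebra $\fs$ of $J$ is {\bf admissible} if it is coisotropic and $\lambda$ vanishes on every product of $m$ chain elements of $\fs$. For any subalgebra $\fs$ we put
\begin{gather*}
\fl(\fs)=\{a\in\fs\mid\lambda(a\fs)=0\},\qquad\fr(\fs)=\{b\in\fs\mid\lambda(\fs b)=0\},\\
\ft(\fs)=\{y\in\fs\mid\lambda(y\,\fl(\fs))=0\}.
\end{gather*}
Thus $\fl(\fs)$ and $\fr(\fs)$ are the two kernels of the bilinear form $\lambda(xy)$ on $\fs$. They have the same dimension.\hfill$\square$
\end{Defn}

By \ref{vanish} the algebra $J$ is admissible. Note that $x\in\ft(\fs)$ if and only if there is $x'\in\fs$ with $\lambda(xy)=\lambda(yx')$ for all $y\in\fs$. It follows that $\ft(\fs)$ is a subalgebra. It equals $\fs$ if and only if $\fl(\fs)=\fr(\fs)$.

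\begin{Lemma}\label{end}
If $\fs$ is admissible and $\fl(\fs)=\fr(\fs)$, then $\lambda(\fs^m)=0$.
\end{Lemma}
\begin{proof}
The form $\lambda(xy)$ is non-degenerate on $\fs/\fl(\fs)$. So every element of $\fs$ can be extended to a chain in both directions.
\end{proof}

\begin{Lemma}\label{move}
Let $\fs$ be admissible and let $\fa$ be a subspace of $\fl(\fs)$ such that $\fs'=\{y\in\fs\mid\lambda(y\fa)=0\}$ is a subalgebra. Then $\fs'$ is admissible. The same holds with left and right interchanged.
\end{Lemma}
\begin{proof}
We have $\fa\subseteq\fs'$. The linear forms on $\fs$ which vanish on $\fs'$ are those of the shape $y\mapsto\lambda(ya)=\lambda([y,a])$ with $a\in\fa$.

Let $x\in\fs'^\perp$. Then $x-a\in\fs^\perp\subseteq\fs$ for some $a\in\fa$. For $a'\in\fa$ we get $\lambda((x-a)a')=\lambda([x-a,a'])=0$. Hence $x\in\fs'$, and $\fs'$ is coisotropic.

Let $(x^{(j)})$ be a chain in $\fs'$. There are $a^{(j)}\in\fa$ with
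\[
\lambda(x^{(j)}y)-\lambda(yx^{(j+1)})=\lambda(ya^{(j+1)})\quad\text{for all }y\in\fs.
\]
Since $\lambda(\fa\fs)=0$, the elements $x^{(j)}+a^{(j)}$ form a chain in $\fs$. So for chain elements $x_1,\dots,x_m$ of $\fs'$ we find chain elements $\tilde x_i\in x_i+\fa$ of $\fs$. We replace the factors of $x_1\cdots x_m$ by the $\tilde x_i$, one at a time from left to right. Each replacement changes the value of $\lambda$ by a term $\lambda(way)$. Here $a\in\fa$, the factor $w$ is $1$ or a chain element of $\fs$, the factor $y$ is $1$ or lies in $\fs$, and $w,y$ are not both $1$. If $w=1$, the term lies in $\lambda(\fa\fs)=0$. Otherwise it equals $\lambda(ayw')=0$, where $w'$ follows $w$ in its chain. Hence $\lambda(x_1\cdots x_m)=\lambda(\tilde x_1\cdots\tilde x_m)=0$.

The last statement follows by passing to the opposite algebra, which only reverses chains.
\end{proof}

We can now prove the first main result of the paper.

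\begin{Theorem}\label{short}
Let $m\geq2$ and $N\leq6m$. Then every $\lambda\in\fu^\vee$ has a symmetric polarization $\fh$ with $\lambda(\fh^m)=0$.
\end{Theorem}
\begin{proof}
Let $\fs$ be a symmetric admissible subalgebra of minimal dimension. By \ref{end} and \ref{vergne} it suffices to show that $\fl(\fs)=\fr(\fs)$.

Suppose not. Then $\ft(\fs)$ is a proper subalgebra of the nilpotent algebra $\fs$, so $\ft(\fs)+\fs^2\neq\fs$. Choose a linear form $\alpha\neq0$ on $\fs$ which vanishes on $\ft(\fs)+\fs^2$. It has the shape $\alpha(y)=\lambda(ya)$ with $a\in\fl(\fs)$. Its kernel $\fs'$ contains $\fs^2$ and is therefore a subalgebra. By \ref{move} it is admissible. By minimality it is not symmetric, and in particular we are in type $\fB$, $\fC$ or $\fD$.

Put $b=a^*$. Then $\lambda(\fs b)=0$ and $\lambda(by)=-\alpha(y^*)$ for $y\in\fs$. Moreover
\[
\alpha(b)=\lambda(a^*a)=-\lambda((a^*a)^*)=-\lambda(a^*a),
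\]
and this is zero as $p$ is odd. Hence $b\in\fr(\fs')$. The right hand version of \ref{move} shows that the subalgebra
\[
\{y\in\fs'\mid\lambda(by)=0\}=\fs'\cap\fs'^*
\]
is admissible. It is symmetric and smaller than $\fs$, a contradiction.
\end{proof}

\section{The Main Theorem}

We draw the consequences of \ref{short} for characters and conjugacy classes. After that we show that the bound cannot be improved. The symbol $\zeta_r$ denotes a primitive complex $r$-th root of unity.

\begin{Theorem}\label{main}
Let $U$ be of type $\fA$, $\fB$, $\fC$ or $\fD$, and suppose that $N\leq6p$. Then $\cO\mapsto\psi_\cO$ is a bijection from the coadjoint orbits onto the irreducible complex characters of $U$. In particular the character attached to $\cO$ has degree $|\cO|^{1/2}$.
\end{Theorem}
\begin{proof}
Let $\lambda\in\cO$. We apply \ref{short} with $m=p$ and obtain a symmetric polarization $\fh$ with $\lambda(\fh^p)=0$. The terms of degree less than $p$ in the Campbell--Hausdorff series have denominators prime to $p$. So for $x,y\in\fh$ we have $E(x)E(y)=E(z)$ with
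\[
z\equiv x+y\quad\text{modulo }[\fh,\fh]+\fh^p.
\]
Hence $E(x)\mapsto\theta(\lambda(x))$ is a linear character of $1+\fh$. By \ref{induce}, the function $\psi_\cO$ is induced from its restriction to $(1+\fh)\cap U$. Thus the Kirillov functions are characters. As they form an orthonormal basis of the class functions, they are precisely the irreducible ones.
\end{proof}

\begin{Theorem}\label{conj}
Let $m\geq2$ and $N\leq6m$, with no further condition on $p$. If $g,g'\in U$ satisfy $g'-g\in(g-1)^m\F_q[g]$, then $g$ and $g'$ are conjugate in $U$.
\end{Theorem}
\begin{proof}
Write $g=E(x)$ and $g'=E(x')$. Then $x'-x\in x^m\F_q[x]$, and $x,x'$ generate the same subalgebra of $J$. Let $\lambda\in\cO$ and choose $\fh$ as in \ref{short}. For $h\in U$ we have $hxh^{-1}\in\fh$ if and only if $hx'h^{-1}\in\fh$. In that case the two elements are congruent modulo $\fh^m$, so $\lambda$ takes the same value on them. By \ref{induce} we get $\psi_\cO(g)=\psi_\cO(g')$ for all $\cO$, and these functions separate conjugacy classes.
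\end{proof}

For the converse in type $\fA$ we quote the following result.

\begin{Theorem}[Marberg \cite{exotic}]\label{marberg}
Let $r>1$ be a power of $p$ and $N>6r$. Then $U_N(q)$ has an irreducible character with a value outside $\Q(\zeta_r)$.\hfill$\square$
\end{Theorem}

In the other types we obtain such characters from a cross-ratio.

\begin{Prop}\label{example}
Let $U$ be of type $\fB$, $\fC$ or $\fD$, let $r>1$ be a power of $p$, and suppose that $N\geq6r+15$. Then $U$ contains an element $g$ which is not conjugate to $g^{1+r}$. Hence some irreducible character of $U$ has a value outside $\Q(\zeta_r)$.
\end{Prop}
\begin{proof}
The group $U$ of degree $N$ is a retract of the group of the same type and degree $N+2$. So it suffices to treat $N=6s$ in type $\fC$, $N=6s+2$ in type $\fD$ and $N=6s+3$ in type $\fB$, where $s=r+2$. Note that $s$ is odd. Put $\eta=0$ in type $\fC$ and $\eta=1$ otherwise, and let $c(X)=1+X^2$.

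Let $V$ be the direct sum of cyclic $\F_q[X]$-modules $\F_q[X]/(X^{4s+\eta})$ and $\F_q[X]/(X^{2s+\eta})$ with generators $a$ and $b$, and let $x$ be multiplication by $X$. We make the two summands orthogonal and define
\begin{align*}
\langle f_1a,f_2a\rangle&=\text{coefficient of }X^{4s+\eta-1}\text{ in }f_1(X)f_2(-X),\\
\langle f_1b,f_2b\rangle&=\text{coefficient of }X^{2s+\eta-1}\text{ in }f_1(X)f_2(-X)/c(X).
\end{align*}
In type $\fB$ we add an orthogonal anisotropic line on which $x$ is zero. The form is non-degenerate, alternating for $\eta=0$ and symmetric for $\eta=1$, and $x^*=-x$. Put $a'=x^{2s+\eta}a$ and $b'=x^{s+\eta}b$. The submodules
\[
Y_1=\F_q[x]\,x^sa',\qquad Y_2=\F_q[x](a'+b'),\qquad Y_3=\F_q[x]a'+\F_q[x]b'
\]
are nested, totally isotropic and of dimensions $s$, $2s$ and $3s$. The module $Y_3^\perp$ is generated by $x^{2s}a$, $x^sb$ and, in type $\fB$, the additional line. Since $s$ is odd, the definition of the form gives
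\[
Y_2^\perp=Y_3^\perp+\F_q[x]\,(x^sa+c(x)b).
\]
For $\eta=1$ the vectors $x^{2s}a$ and $x^sb$ are orthogonal with squares $1$ and $-1$, so the form is split. Moreover $x$ is zero on $Y_3^\perp/Y_3$. We can therefore refine $Y_1\subset Y_2\subset Y_3$ to a maximal isotropic flag stable under $x$. We take $U$ to be the group of this flag, so that $x\in\fu$.

The module $Y_3/Y_1$ is free over $R=\F_q[X]/(X^s)$ with basis $a',b'$. It contains the four submodules
\begin{gather*}
Ra'=x^{2s+\eta}V/Y_1,\qquad Rb'=(Y_3\cap\ker x^s)/Y_1,\\
R(a'+b')=Y_2/Y_1,\qquad R(a'+cb')=x^{s+\eta}Y_2^\perp/Y_1.
\end{gather*}
Let $g=E(x)$. From $g^{1+r}-g=g(g-1)^r$ we get $g^{1+r}=E(f(x))$, where $f(X)\equiv X+X^r$ modulo $X^{r+1}$. Suppose that $h\in U$ satisfies $hxh^{-1}=f(x)$. Then $h$ preserves the four submodules, and it is semilinear for the automorphism $X\mapsto f(X)$ of $R$. The first three submodules show that $h$ multiplies $a'$ and $b'$ by the same unit of $R$. The fourth then gives $c(f(X))=c(X)$ in $R$. But $c(f(X))-c(X)=2X^{r+1}\neq0$ in $R$, a contradiction.
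\end{proof}

\begin{Cor}\label{range}
The Kirillov functions are the irreducible characters of $U_N(q)$ if and only if $N\leq6p$. In types $\fB$, $\fC$ and $\fD$ they are the irreducible characters for $N\leq6p$, and they are not for $N\geq6p+15$. The negative statements remain true if $E$ is replaced by any other bijection $\fu\to U$.
\end{Cor}
\begin{proof}
The right hand side of \eqref{formula} lies in $\Q(\zeta_p)$. So the claim follows from \ref{main}, \ref{marberg} and \ref{example}.
\end{proof}

\begin{Cor}\label{field}
Let $e$ be the least positive integer with $N\leq6p^e$, and let $K$ be the field generated by the values of the irreducible characters of $U$. Then $K\subseteq\Q(\zeta_{p^e})$. In type $\fA$ equality always holds. In the other types it holds if $e=1$ or $N\geq6p^{e-1}+15$.
\end{Cor}
\begin{proof}
Let $l\equiv1$ modulo $p^e$ be a positive integer and $g\in U$. Then $g^l-g$ is a multiple of $(g-1)^{p^e}$ in $\F_q[g]$. By \ref{conj} the elements $g$ and $g^l$ are conjugate. This proves $K\subseteq\Q(\zeta_{p^e})$.

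Since $U$ has a quotient of order $p$, we have $\zeta_p\in K$, which settles the case $e=1$. Let $e\geq2$. If $p=2$, then $U$ has the quotient $U_{13}(q)$, whose field is $\Q(\zeta_4)$ by \ref{marberg} and the first part. So $\zeta_4\in K$ in this case. It follows for every $p$ that $K=\Q(\zeta_{p^i})$ for some $i\leq e$. By \ref{marberg} and \ref{example} we have $i=e$.
\end{proof}

In type $\fA$ our results also restrict the shape of the irreducible characters when the orbit method fails.

\begin{Cor}
Let $m\geq2$ and $N\leq6m$. For every $q$, each irreducible character of $U_N(q)$ is induced from a character of some subgroup $1+\fs$ which is trivial on $1+\fs^m$, where $\fs$ is a subalgebra of $J$.
\end{Cor}
\begin{proof}
For a linear form $\lambda$ let $\fs$ be the limit of the sequence $J\supseteq\ft(J)\supseteq\ft(\ft(J))\supseteq\cdots$, and put $\fl=\fl(\fs)$. Marberg \cite{iterative} proved that every irreducible character of $1+J$ is, for some $\lambda$, induced from an irreducible character of $1+\fs$ lying over the linear character $1+x\mapsto\theta(\lambda(x))$ of $1+\fl$. By \ref{move} and \ref{end} we have $\lambda(\fs^m)=0$. Hence the normal subgroup $1+\fs^m$ of $1+\fs$ lies in $1+\fl$ and in the kernel of this linear character.
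\end{proof}

\begin{Remark}
Let $N\leq12$. Then \ref{conj} applies with $m=2$, so $E(x)$ is conjugate to $1+x$ in $U_N(q)$. Thus \ref{main} contains Evseev's result that Kirillov's original conjecture holds for $N\leq12$, now with a proof that needs no computer. By \ref{field} the example $U_{13}(2)$ of Isaacs and Karagueuzian is the first member of a sequence: the field of character values of $U_N(2)$ doubles its degree exactly at $N=13,25,49,\dots$

For $N\leq6p$ the coadjoint orbits give the finest possible refinement of the supercharacter theories of \cite{andre} and \cite{AN}, in type $\fC$ as well as in types $\fB$ and $\fD$. In types $\fB$, $\fC$ and $\fD$ we have not decided the validity of the orbit method in the window $6p<N<6p+15$. Nor do our arguments apply to the exceptional groups, since they use the associative algebra $J$. One may ask whether, for all split groups in good characteristic, the correct condition is $h\leq6p$ with $h$ the Coxeter number. For $GL_N(q)$ this is \ref{range}.\hfill$\square$
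\end{Remark}

\end{document}
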